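\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Akcoglu's theorem on vector-valued and mixed-norm spaces]
{Akcoglu's ergodic theorem for positive contractions acting on vector-valued and mixed-norm Lebesgue spaces}
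\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Akcoglu's theorem states that the ergodic averages of a positive contraction on $L^p$, $1<p<\infty$, satisfy a maximal inequality and converge almost everywhere. We prove the same for every positive contraction on a Bochner space $L^p(\mu;F)$, where $F$ is an arbitrary reflexive Banach lattice, and for every positive contraction on a mixed-norm Lebesgue space $L^{(p_1,\dots,p_d)}$ with exponents in $(1,\infty)$. Nothing is assumed about the action of the operator on any other space. On $L^q(L^p)$, the best constant in the maximal inequality is
\[
 \frac{q}{q-1}\,\max\Big\{1,\frac{q-1}{p-1}\Big\}^{1/p}.
\]
We also determine exactly which exponents in $[1,\infty]^d$ admit the maximal inequality, and which admit the pointwise theorem.

These results follow from a geometric criterion: it suffices that the norming vectors of an increasing chain of positive functionals have a common majorant of controlled norm. The criterion also applies to Orlicz and Musielak--Orlicz spaces under the usual $\Delta_2$-conditions, to Lebesgue spaces with a merely measurable variable exponent bounded away from $1$ and $\infty$, and to Lorentz spaces with indices $1<q\le p<\infty$.
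\end{abstract}

\maketitle

\section{Introduction}

For operators that preserve positivity, a norm bound can be enough to force almost everywhere convergence of time averages. More precisely, let $T$ be a \emph{positive contraction} on a Banach lattice of functions, that is, a linear operator with $\|T\|\le1$ and $Tf\ge0$ for all $f\ge0$. Its \emph{ergodic averages} are
\[
 A_n:=A_n(T):=\frac1n\sum_{j=0}^{n-1}T^j\qquad\text{for } n\in\N .
\]
The two basic questions are whether the supremum of the functions $|A_nf|$ is controlled in norm by $f$, and whether $A_nf$ converges almost everywhere.

\subsection{The different versions of the ergodic theorem}

On Lebesgue spaces, both questions were answered in \cite{Akcoglu}; see also \cite{Krengel}. Throughout, $p'$ denotes the exponent conjugate to $p$.

\begin{thm*}[Akcoglu]
Let $1<p<\infty$, let $T$ be a positive contraction on $L^p(\mu)$, and let $f\in L^p(\mu)$. Then $\|\sup_n|A_nf|\,\|_{L^p}\le p'\,\|f\|_{L^p}$, and $A_nf$ converges almost everywhere.
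\end{thm*}

There are two natural ways of extending this statement to functions of several variables. In the \emph{vector-valued version}, whose study goes back at least to Guerre and Raynaud \cite{GR}, $T$ is a positive contraction on the Bochner space $L^p(\mu;F)$ for a reflexive Banach lattice $F$. One asks whether $\sup_n\|A_nf(\bullet)\|_F$ belongs to $L^p(\mu)$, and whether $A_nf(\omega)$ converges in $F$ for almost every $\omega$.

In the \emph{mixed-norm version}, $T$ acts on one of the spaces of Benedek and Panzone \cite{BP}. Given $\sigma$-finite measures $\mu_1,\dots,\mu_d$ with product $\mu$, and given $\bp=(p_1,\dots,p_d)\in[1,\infty]^d$, the space $L^{\bp}(\mu)$ is defined by the norm
\[
 \|f\|_{L^{\bp}}:=\Big\|\cdots\big\|\,\|f\|_{L^{p_1}(\mu_1)}\big\|_{L^{p_2}(\mu_2)}\cdots\Big\|_{L^{p_d}(\mu_d)} .
\]
Thus $p_1$ is the innermost exponent, and $L^{(p,q)}=L^q(L^p)$ for finite $p,q$. Here one asks whether $\sup_n|A_nf|\in L^{\bp}$. This is stronger than the vector-valued question for the same space, because the supremum stands inside all of the norms.

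Akcoglu's proof dilates $T$ to a positive isometry, and his dilation theorem already fails on $L^q(L^p)$; see \cite{GR}. To the best of our knowledge, both versions have remained open for general positive contractions, even on that space.

\subsection{Our contribution}

We prove both versions, and we determine how far the mixed-norm version extends. Our results are the following:
\begin{itemize}
\item The vector-valued maximal inequality holds with Akcoglu's constant $p'$ for \emph{every} Banach lattice $F$. If $F$ is reflexive, the averages converge almost everywhere.

\item The mixed-norm version holds for all $d\in\N$ and all $\bp\in(1,\infty)^d$, with an explicit constant. This constant is optimal for $d=2$, and more generally whenever the exponents first decrease and then increase.

\item On $\R^d$, the pointwise theorem fails as soon as one exponent equals $1$ or $\infty$. The maximal inequality holds precisely when no exponent equals $1$ and all infinite exponents are innermost.

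\item We isolate a property of the norm of a function space, the \emph{chain property}, which implies the maximal inequality for all positive contractions. We verify it for norms given by a submodular convex functional with suitable growth. This extends Akcoglu's theorem to Orlicz, variable exponent, and Lorentz spaces.
\end{itemize}

\subsection{Related work}\label{sub:Related}

The earlier almost everywhere results on these spaces that we know of restrict the operator. A first group assumes bounds on more than one space. Chacon \cite{Chacon62} treated operators that contract both $L^1(\mu;F)$ and $L^\infty(\mu;F)$, and maximal inequalities on Orlicz and Lorentz spaces are known for $L^1$--$L^\infty$ contractions; see \cite{BRV}. A second group concerns tensor extensions $T_0\otimes\mathrm{id}$ of scalar operators. It includes the inequalities of Fefferman and Stein \cite{FS} and of Bagby \cite{Bagby}, and their ergodic forms in \cite{CD,Xu}. A third group concerns isometries; see \cite{GR,ElBerdan} for Bochner spaces and \cite{BH} for other function spaces. Fackler and Gl\"uck \cite{FG} construct dilations on super-reflexive spaces for the weakly closed convex hull of the invertible isometries. Weaker modes of convergence for positive contractions on Banach lattices are studied in \cite{AS}.

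The work closest to ours is the recent paper of Ghorui, Hong, and Ray \cite{GHR}, who prove Akcoglu's maximal inequality on non-commutative $L^p$-spaces without using dilations. Adapting a proof of the dual Doob inequality due to Asmar and Montgomery-Smith \cite{AM}, they write the dual expression as the last term of a monotone recursion $g_k=s_k+T^*g_{k-1}$, telescope, and dominate all powers $g_k^{p'-1}$ by a single element. We use their recursion and their telescoping argument in Section~\ref{sub:Maximal}, and the chain property is an abstract form of their last step. On a commutative $L^p$-space that step is immediate, since $g\mapsto g^{p'-1}$ is increasing. On $L^q(L^p)$, the corresponding map is
\[
 g\longmapsto g(x,y)^{p'-1}\,\|g(\bullet,y)\|_{L^{p'}}^{\,q'-p'},
\]
which is \emph{not} increasing if $q>p$. The additional factor in our best constant measures this failure of monotonicity. For general lattice norms the conclusion itself is false; see Appendix~\ref{sec:Renorming}.

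Two further ideas are borrowed. Our use of submodularity is a variant of the comparison argument of Topkis \cite{Topkis}. For the lower bounds, we use Neveu's method of approximating conditional expectations by ergodic averages \cite{Neveu}.

\subsection{Structure of the paper}

Section~\ref{sec:Results} contains the statements of all main results. In Section~\ref{sec:ErgodicProof} we derive the ergodic theorem from the chain property, and in Section~\ref{sec:ChainProofs} we verify this property for concrete spaces. Section~\ref{sec:Sharpness} shows that the constant and the range of exponents are optimal. The two appendices contain an approximation lemma and an example showing that the ergodic theorem is not stable under small changes of the norm.

\section{Akcoglu's theorem for vector-valued and mixed-norm Lebesgue spaces}\label{sec:Results}

All measures are $\sigma$-finite. We work with real scalars; the complex case follows from $|A_nf|\le A_n|f|$ and by splitting $f$ into real and imaginary parts.

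A \emph{Banach function space} on $(\Omega,\mu)$ is a Banach space $E$ of classes of measurable functions with two properties. First, if $y$ is measurable and $|y|\le|x|$ with $x\in E$, then $y\in E$ and $\|y\|\le\|x\|$. Second, $E$ has the \emph{Fatou property}: if $0\le x_n\nearrow x$ and $\sup_n\|x_n\|<\infty$, then $x\in E$ and $\|x\|=\sup_n\|x_n\|$. We write $E^*$ for the Banach dual, and $E_+$ and $E^*_+$ for the positive cones.

Given a Banach lattice $F$ and a strongly measurable function $f:\Omega\to F$, we write $|f|_F$ for the scalar function $\omega\mapsto\|f(\omega)\|_F$. The space $E(F)$ consists of all such $f$ with $|f|_F\in E$. It is a Banach lattice with the pointwise order and the norm $\|\,|f|_F\|_E$. For $E=L^{\bp}(\mu)$ we denote it by $L^{\bp}(\mu;F)$. The \emph{maximal function} associated to an operator $T$ on $E(F)$ is
\[
 M_Tf:=\sup_{n\in\N}|A_nf|_F .
\]
Finally, for $\bp\in(1,\infty)^d$ we set $r_i:=\min\{p_1,\dots,p_i\}$ and
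\begin{equation}\label{eq:Constant}
 C(\bp):=p_d'\,\prod_{i=1}^{d-1}\max\Big\{1,\frac{p_{i+1}-1}{p_i-1}\Big\}^{1/r_i}.
\end{equation}
The following theorem contains the vector-valued version (take $d=1$) and the mixed-norm version (take $F=\R$).

\begin{theorem}\label{thm:Main}
Let $\bp\in(1,\infty)^d$, let $F$ be a Banach lattice, and let $T$ be a positive contraction on $L^{\bp}(\mu;F)$. For every $f\in L^{\bp}(\mu;F)$, we have:
\begin{enumerate}
\item $\|M_Tf\|_{L^{\bp}}\le C(\bp)\,\|f\|_{L^{\bp}(\mu;F)}$.
\item If $F$ is reflexive, there is $\bar f\in L^{\bp}(\mu;F)$ with $T\bar f=\bar f$ and
\[
 \lim_{N\to\infty}\Big\|\sup_{n\ge N}|A_nf-\bar f|_F\Big\|_{L^{\bp}}=0 .
\]
In particular, $A_nf(\omega)\to\bar f(\omega)$ in the norm of $F$ for almost every $\omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
See Section~\ref{sub:MixedChain}.
\end{proof}

For two variables, and for many exponents in more variables, the constant cannot be improved even for scalar functions.

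\begin{theorem}\label{thm:BestConstant}
Let $\bp\in(1,\infty)^d$ satisfy $p_1\ge\dots\ge p_m\le\dots\le p_d$ for some $m\in\{1,\dots,d\}$, which is always the case if $d\le2$. Then
\[
 C(\bp)=p_d'\,\Big(\frac{p_d-1}{p_m-1}\Big)^{1/p_m}
\]
is the smallest constant $C$ such that $\|M_Tf\|_{L^{\bp}}\le C\,\|f\|_{L^{\bp}}$ for all positive contractions $T$ on $L^{\bp}(\R^d)$ and all $f\in L^{\bp}(\R^d)$.
\end{theorem}

\begin{proof}
See Section~\ref{sub:BestConstant}.
\end{proof}

When the exponents $1$ and $\infty$ are allowed, the two parts of Theorem~\ref{thm:Main} have different ranges of validity.

\begin{theorem}\label{thm:Exponents}
Let $\bp\in[1,\infty]^d$.
\begin{enumerate}
\item The operator $M_T$ is bounded on $L^{\bp}(\R^d)$ for every positive contraction $T$ if and only if there is $k\in\{0,\dots,d\}$ with $p_i=\infty$ for $i\le k$ and $1<p_i<\infty$ for $i>k$.
\item The averages $A_nf$ converge almost everywhere for every positive contraction $T$ on $L^{\bp}(\R^d)$ and every $f\in L^{\bp}(\R^d)$ if and only if $\bp\in(1,\infty)^d$.
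\end{enumerate}
\end{theorem}

\begin{proof}
See Section~\ref{sub:Exponents}.
\end{proof}

\subsection{A geometric criterion for the ergodic theorem}

Theorem~\ref{thm:Main} depends on a single property of the norm, in which no operator appears.

\begin{definition}\label{def:Chain}
Let $E$ be a Banach function space and let $\theta>0$. A \emph{chain} in $E^*$ is a finite sequence $0\le g_1\le\dots\le g_N$. The \emph{chain constant} $\kappa_\theta(E)\in[0,\infty]$ is the infimum of all $K\ge0$ with the following property. For every chain and every $\eps>0$, there are $x_1,\dots,x_N\in E_+$ such that, for all $n\in\{1,\dots,N\}$,
\begin{gather}
 \|x_n\|\le1\qquad\text{and}\qquad\la g_n,x_n\ra\ge\|g_n\|-\eps,\label{eq:Norming}\\
 \Big\|\max_{k\le n}\|g_k\|^\theta\,x_k\Big\|\le K\,\|g_n\|^\theta+\eps.\label{eq:Majorant}
\end{gather}
We say that $E$ has the \emph{chain property} if $\kappa_\theta(E)<\infty$ for some $\theta>0$.
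\end{definition}

Because of the term $\eps$ in \eqref{eq:Majorant}, the value $K=\kappa_\theta(E)$ is itself admissible when it is finite. For a vanishing term $g_k=0$, one can always choose $x_k=0$.

\begin{theorem}\label{thm:Criterion}
Let $E$ be a Banach function space with the chain property, let $F$ be a Banach lattice, and let $T$ be a positive contraction on $E(F)$. For every $f\in E(F)$, we have:
\begin{enumerate}
\item $\|M_Tf\|_E\le(1+\theta)\,\kappa_\theta(E)\,\|f\|_{E(F)}$ for all $\theta>0$.
\item If $A_nf\to\bar f$ in $E(F)$, then $T\bar f=\bar f$ and $\|\sup_{n\ge N}|A_nf-\bar f|_F\|_E\to0$ as $N\to\infty$. In particular, $A_nf\to\bar f$ almost everywhere.
\end{enumerate}
If $E$ and $F$ are reflexive, then the hypothesis of (2) holds for every $f$.
\end{theorem}

\begin{proof}
See Section~\ref{sec:ErgodicProof}.
\end{proof}

\subsection{Spaces with the chain property}

The next two propositions, proved in Section~\ref{sub:MixedChain}, let us estimate the chain constant of a mixed norm one variable at a time. For $r\in[1,\infty)$, recall that $E$ is \emph{$r$-convex with constant one} if $\|(\sum_k|u_k|^r)^{1/r}\|^r\le\sum_k\|u_k\|^r$ for all finite families in $E$. For $r=1$ this is no restriction.

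\begin{proposition}\label{prop:ChangeExponent}
Let $E$ be a Banach function space that is $r$-convex with constant one, and let $0<\sigma\le\theta$. Then
\[
 \kappa_\theta(E)\le\kappa_\sigma(E)\le(\theta/\sigma)^{1/r}\,\kappa_\theta(E).
\]
In particular, the chain constants of any Banach function space are all finite or all infinite.
\end{proposition}

If $E$ is a reflexive Banach function space on $\Omega$ and $(Y,\nu)$ is a further measure space, we identify $L^q(\nu;E)$, $1<q<\infty$, in the usual way with a reflexive Banach function space on $\Omega\times Y$. Its dual is $L^{q'}(\nu;E^*)$ with the pointwise order; see \cite{HNVW,Lin}.

\begin{proposition}\label{prop:Bochner}
Let $E$ be a reflexive Banach function space and let $1<q<\infty$. Then
\[
 \kappa_{q'-1}\big(L^q(\nu;E)\big)\le\kappa_{q'-1}(E).
\]
\end{proposition}

Our second source of examples consists of norms defined by a convex functional.

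\begin{theorem}\label{thm:Modular}
Let $E$ be a reflexive Banach function space. Let $\varrho:E\to[0,\infty)$ be convex, with $\varrho(0)=0$ and $\varrho(x)\le\varrho(y)$ whenever $|x|\le|y|$. Assume that
\begin{enumerate}
\item[(a)] $\varrho$ is bounded on bounded sets, and $\varrho(x)/\|x\|\to\infty$ as $\|x\|\to\infty$;
\item[(b)] $\varrho$ is \emph{submodular}: $\varrho(x\vee y)+\varrho(x\wedge y)\le\varrho(x)+\varrho(y)$ for all $x,y\in E_+$;
\item[(c)] the norm of $E$ is either the Luxemburg norm $\inf\{\lambda>0:\varrho(x/\lambda)\le1\}$ or the Orlicz norm $\inf_{t>0}t^{-1}(1+\varrho(tx))$.
\end{enumerate}
Then $E$ has the chain property.
\end{theorem}

To state the consequences, let $\Phi:\Omega\times[0,\infty)\to[0,\infty)$ be measurable in the first variable and an $N$-function in the second, and let $\Phi^*$ be its complementary function. We assume that $\Phi(\bullet,t)$ and $\Phi^*(\bullet,t)$ are integrable over sets of finite measure. The \emph{$\Delta_2$-condition} for $\Phi$ requires that $\Phi(\omega,2t)\le K\,\Phi(\omega,t)+b(\omega)$ for some $K>0$ and $b\in L^1(\mu)$.

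\begin{corollary}\label{cor:Examples}
Each of the following spaces $E$ is reflexive and has the chain property:
\begin{enumerate}
\item the Orlicz or Musielak--Orlicz space $L^\Phi(\mu)$, with the Luxemburg or the Orlicz norm, if $\Phi$ and $\Phi^*$ satisfy the $\Delta_2$-condition;
\item the space $L^{p(\bullet)}(\mu)$, for any measurable exponent with $1<\operatorname{ess\,inf}p\le\operatorname{ess\,sup}p<\infty$;
\item the Lorentz space with norm $\big(\int_0^\infty x^*(t)^q\,t^{q/p-1}\,dt\big)^{1/q}$, where $x^*$ is the decreasing rearrangement of $x$ and $1<q\le p<\infty$;
\item any space obtained from these by finitely many passages from $E$ to $L^s(\nu;E)$ with $1<s<\infty$.
\end{enumerate}
Consequently, if $T$ is a positive contraction on $E$, or on $E(F)$ for a reflexive Banach lattice $F$, then $M_T$ is bounded and $A_nf$ converges almost everywhere for every $f$.
\end{corollary}

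Theorem~\ref{thm:Modular} and Corollary~\ref{cor:Examples} are established in Section~\ref{sub:Modular}.

\section{Proving the ergodic theorem for spaces with the chain property}\label{sec:ErgodicProof}

This section contains the proof of Theorem~\ref{thm:Criterion}. We abbreviate $X:=E(F)$. By Proposition~\ref{prop:ChangeExponent}, whose proof does not use this section, all constants $\kappa_\theta(E)$ are finite.

\subsection{The maximal inequality}\label{sub:Maximal}

The dual of $X$ need not be a space of $F^*$-valued functions. The following lemma provides a substitute for the pointwise norm of a functional.

\begin{lemma}\label{lem:Hat}
For $g\in X_+^*$ and $x\in E_+$, define
\[
 \la\widehat g,x\ra:=\sup\big\{\la g,z\ra: z\in X_+\text{ and }|z|_F\le x\big\}.
\]
This extends to a functional $\widehat g\in E^*_+$ with $\|\widehat g\|=\|g\|$. Moreover, $0\le g\le h$ implies $\widehat g\le\widehat h$.
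\end{lemma}

\begin{proof}
The supremum lies between $0$ and $\|g\|\,\|x\|$, and it is positively homogeneous in $x$. It is superadditive in $x$ by the triangle inequality in $F$. If $z\in X_+$ and $|z|_F\le x_1+x_2$, then the functions $z_i:=\frac{x_i}{x_1+x_2}\,z$, with $0/0:=0$, belong to $X_+$ and satisfy $z=z_1+z_2$ and $|z_i|_F\le x_i$. Hence the supremum is also subadditive. It therefore extends to a positive linear functional of norm at most $\|g\|$. The reverse inequality follows from $\la g,z\ra\le\la\widehat g,|z|_F\ra$ for $z\in X_+$, since the norm of a positive functional can be computed on $X_+$. The last claim is clear.
\end{proof}

\begin{proof}[Proof of Part (1) of Theorem~\ref{thm:Criterion}]
Since $|A_nf|\le A_n|f|$ in the lattice $X$, we may assume that $f\in X_+$. By the Fatou property, it suffices to bound $\max_{n\le N}|A_nf|_F$ for a fixed $N\in\N$.

\medskip\noindent
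\textbf{Step 1} \emph{(Linearization):}
Choose a measurable partition $B_1,\dots,B_N$ of $\Omega$ such that the maximum is attained at the index $n$ on $B_n$. Then $z:=\sum_{n}\one_{B_n}A_nf\in X_+$ satisfies $|z|_F=\max_{n\le N}|A_nf|_F$. Choose $h\in X^*_+$ with $\|h\|\le1$ and $\la h,z\ra=\|z\|$, and define $h_n\in X_+^*$ by $\la h_n,v\ra:=\la h,\one_{B_n}v\ra$. Then
\[
 \Big\|\max_{n\le N}|A_nf|_F\Big\|_E=\Big\la\sum_{n=1}^NA_n^*h_n,\,f\Big\ra .
\]
It thus remains to show that $\|\sum_nA_n^*h_n\|\le(1+\theta)\,\kappa_\theta(E)$.

\medskip\noindent
\textbf{Step 2} \emph{(Constructing a chain):}
Following \cite{GHR}, we set $g_0:=0$ and
\[
 s_k:=\sum_{n=N-k+1}^N\frac{h_n}{n},\qquad g_k:=s_k+T^*g_{k-1}\qquad\text{for } k=1,\dots,N .
\]
We have $g_1\ge g_0$ and $g_{k+1}-g_k=(s_{k+1}-s_k)+T^*(g_k-g_{k-1})$. By induction, $0\le g_1\le\dots\le g_N$. Unwinding the recursion gives
\[
 g_N=\sum_{j=0}^{N-1}(T^*)^js_{N-j}=\sum_{j=0}^{N-1}\,\sum_{n=j+1}^N\frac{(T^*)^jh_n}{n}=\sum_{n=1}^NA_n^*h_n .
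\]

\medskip\noindent
\textbf{Step 3} \emph{(Using the chain property):}
Let $a_k:=\|g_k\|$, so that $0=a_0\le a_1\le\dots\le a_N$, and let $\eps>0$. By Lemma~\ref{lem:Hat}, the functionals $\widehat g_1,\dots,\widehat g_N$ form a chain in $E^*$ with $\|\widehat g_k\|=a_k$. Let $x_1,\dots,x_N$ be the vectors provided by Definition~\ref{def:Chain}. Then
\[
 u:=\max_{k\le N}a_k^\theta\,x_k\qquad\text{satisfies}\qquad\|u\|_E\le\kappa_\theta(E)\,a_N^\theta+\eps .
\]
By the definition of $\widehat g_k$, there is $z_k\in X_+$ with $|z_k|_F\le x_k$ and $\la g_k,z_k\ra\ge a_k-2\eps$. Since $\|Tz_k\|\le\|z_k\|\le1$, we obtain
\[
 a_k-2\eps\le\la s_k,z_k\ra+\la g_{k-1},Tz_k\ra\le\la s_k,z_k\ra+a_{k-1}.
\]
Multiplying by $a_k^\theta$ and summing, we get
\begin{equation}\label{eq:Telescope}
 \frac{a_N^{1+\theta}}{1+\theta}\le\sum_{k=1}^Na_k^\theta\,(a_k-a_{k-1})\le\sum_{k=1}^N\la s_k,a_k^\theta z_k\ra+2N\eps\,a_N^\theta .
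\end{equation}
By the definitions of $s_k$ and $h_n$, the last sum equals $\la h,w\ra$, where
\[
 w:=\sum_{n=1}^N\one_{B_n}\cdot\frac1n\sum_{k=N-n+1}^Na_k^\theta\,z_k .
\]
On $B_n$, the function $w$ is an average of $n$ functions, each of which has pointwise norm at most $u$. Hence $|w|_F\le u$ and $\la h,w\ra\le\|u\|_E$. Letting $\eps\to0$ in \eqref{eq:Telescope} yields $a_N^{1+\theta}\le(1+\theta)\,\kappa_\theta(E)\,a_N^\theta$. This is the bound required in Step~1.
\end{proof}

\subsection{Almost everywhere convergence}

In $L^p$, one shows $T^nv/n\to0$ almost everywhere by summing $p$-th powers. The chain property yields a replacement for this argument.

\begin{lemma}\label{lem:UpperEstimate}
Let $E$ have the chain property. Then there are $C>0$ and $\gamma\in(0,1)$ such that
\[
 \beta_m:=\sup\Big\{\Big\|\max_{i\le m}e_i\Big\|: e_1,\dots,e_m\in E_+,\ \|e_i\|\le1\Big\}\le C\,m^\gamma\qquad\text{for all } m\in\N .
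\]
\end{lemma}

\begin{proof}
The sequence $(\beta_m)$ is non-decreasing, with $\beta_m\le m$ and $\beta_{mn}\le\beta_m\beta_n$. It therefore suffices to find one $m\ge2$ with $\beta_m<m$. We show that $\beta_m=m$ forces $m+1\le2\kappa_1(E)$.

Assume that $\beta_m=m$, and let $0<\delta<1/(m+1)$. Choose $e_1,\dots,e_m$ as above with $\|\max_ie_i\|>m-\delta$. After restricting each $e_i$ to a set on which it attains the maximum, we may assume that $e_i$ vanishes outside $B_i$, for a partition $B_1,\dots,B_m$ of $\Omega$. There is $h\in E_+^*$ with $\|h\|\le1$ and $\sum_i\la h,e_i\ra>m-\delta$. Each summand is at most $1$, and so each exceeds $1-\delta$. Thus, the functionals $h_i:=\la h,\one_{B_i}\bullet\ra$ satisfy $\sum_ih_i=h$ and $\|h_i\|\ge1-\delta$.

Consider the chain $g_k:=\sum_{i\le k}i\,h_i$, $1\le k\le m$. We have $k(1-\delta)\le\|g_k\|\le k$ and $g_k\le(k-1)h+h_k$. Apply Definition~\ref{def:Chain} with $\theta=1$ and $\eps=\delta$. The resulting vectors satisfy
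\[
 \la h_k,x_k\ra\ge\la g_k,x_k\ra-(k-1)\ge1-(m+1)\delta .
\]
With $u:=\max_k\|g_k\|\,x_k$, it follows that
\[
 \kappa_1(E)\,m+\delta\ge\la h,u\ra\ge\sum_{k=1}^m\|g_k\|\,\la h_k,x_k\ra\ge(1-\delta)\big(1-(m+1)\delta\big)\frac{m(m+1)}2 .
\]
Letting $\delta\to0$ proves the claim.
\end{proof}

\begin{proof}[Proof of the remaining claims of Theorem~\ref{thm:Criterion}]
For $v\in X$, put $R_Nv:=\sup_{n\ge N}|A_nv|_F$. Since $A_n(I-T)v=(v-T^nv)/n$, Lemma~\ref{lem:UpperEstimate} applied to the blocks $2^j\le n<2^{j+1}$ gives
\begin{equation}\label{eq:Coboundary}
 \big\|R_{2^J}(I-T)v\big\|_E\le2\,\|v\|\sum_{j\ge J}2^{-j}\beta_{2^j}\xrightarrow[J\to\infty]{}0 .
\end{equation}
Now let $A_nf\to\bar f$ in $X$. Since $(I-T)A_nf\to0$, we have $T\bar f=\bar f$, and hence $A_nf-\bar f=A_n(f-\bar f)$. For each $m\in\N$, write
\[
 f-\bar f=(f-A_mf)+(A_mf-\bar f),
\]
and note that the first summand lies in $(I-T)X$. By \eqref{eq:Coboundary} and Part~(1),
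\[
 \lim_{N\to\infty}\|R_N(f-\bar f)\|_E\le2\,\kappa_1(E)\,\|A_mf-\bar f\|\xrightarrow[m\to\infty]{}0 .
\]
The functions $R_N(f-\bar f)$ decrease and their norms tend to zero, so they tend to zero almost everywhere.

Finally, if $E$ and $F$ are reflexive, then so is $E(F)$; see \cite{Lin}. By the mean ergodic theorem, the averages of a contraction on a reflexive space converge strongly; see \cite[Section~2.1]{Krengel}.
\end{proof}

\section{Proofs for the properties of the chain constants}\label{sec:ChainProofs}

\subsection{Chain constants of mixed norms}\label{sub:MixedChain}

\begin{proof}[Proof of Proposition~\ref{prop:ChangeExponent}]
Consider a chain $g_1\le\dots\le g_N$, where we may assume $g_1\ne0$. Put $a_k:=\|g_k\|$ and $a_0:=0$. The first inequality follows from $a_k^\theta\le a_n^{\theta-\sigma}a_k^\sigma$ for $k\le n$.

For the second, assume that $K:=\kappa_\theta(E)<\infty$, and choose $x_k$ as in Definition~\ref{def:Chain} for the exponent $\theta$ and a given $\eps>0$. Set
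\[
 u_0:=0,\qquad u_k:=\max_{j\le k}a_j^\theta\,x_j,\qquad c_k:=a_k^{(\sigma-\theta)r}.
\]
The functions $u_k$ increase and the numbers $c_k$ decrease. Hence, for $j\le n$, we have pointwise
\[
 (a_j^\sigma x_j)^r\le c_j\,u_j^r\le\sum_{k=1}^nc_k\,(u_k^r-u_{k-1}^r)=c_n\,u_n^r+\sum_{k=1}^{n-1}(c_k-c_{k+1})\,u_k^r .
\]
The coefficients on the right are non-negative, so we can apply $r$-convexity. We then insert $\|u_k\|\le Ka_k^\theta+\eps$ and sum by parts again:
\begin{align*}
 \Big\|\max_{j\le n}a_j^\sigma x_j\Big\|^r
 &\le c_n\|u_n\|^r+\sum_{k=1}^{n-1}(c_k-c_{k+1})\|u_k\|^r
 \le K^r\sum_{k=1}^nc_k\,\big(a_k^{\theta r}-a_{k-1}^{\theta r}\big)+o(1)\\
 &\le K^r\int_0^{a_n}t^{(\sigma-\theta)r}\,\theta r\,t^{\theta r-1}\,dt+o(1)
 =K^r\,\frac\theta\sigma\,a_n^{\sigma r}+o(1).
\end{align*}
Here $o(1)\to0$ as $\eps\to0$, with the chain fixed. This proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Bochner}]
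Put $\theta:=q'-1$, so that $\theta q=q'$, and assume that $K:=\kappa_\theta(E)<\infty$. Let $g_1\le\dots\le g_N$ be a chain in $L^{q'}(\nu;E^*)$.

By approximating $g_1$ and the increments $g_k-g_{k-1}$ by positive simple functions, we can approximate the chain in norm by chains of simple functions. All terms in \eqref{eq:Norming} and \eqref{eq:Majorant} depend continuously on $(g_1,\dots,g_N)$, uniformly for $x_1,\dots,x_N$ in the unit ball. We may therefore assume that the $g_k$ are simple. In particular, they vanish outside a set $Y_0$ of finite measure.

Write $a_k:=\|g_k\|$ and $\alpha_k(y):=\|g_k(y)\|_{E^*}$, and let $\delta>0$. As $y$ varies, only finitely many chains $(g_k(y))_{k\le N}$ in $E^*$ occur. Applying Definition~\ref{def:Chain} to each of them, we find simple functions $b_k:Y\to E_+$ with $\|b_k(y)\|\le1$ and
\[
 \la g_k(y),b_k(y)\ra\ge\alpha_k(y)-\delta,\qquad
 \Big\|\max_{k\le n}\alpha_k(y)^\theta\,b_k(y)\Big\|_E\le K\,\alpha_n(y)^\theta+\delta\,\one_{Y_0}(y).
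\]
Define $x_k:=a_k^{-\theta}\,\alpha_k^\theta\,b_k$ if $a_k>0$, and $x_k:=0$ otherwise. Since $\|\alpha_k^\theta\|_{L^q(\nu)}=a_k^\theta$, we have $\|x_k\|\le1$. If $a_k>0$, H\"older's inequality gives
\[
 \la g_k,x_k\ra\ge a_k^{-\theta}\int_{Y_0}\alpha_k^\theta\,(\alpha_k-\delta)\,d\nu\ge a_k-\delta\,\nu(Y_0)^{1/q'} .
\]
Furthermore,
\[
 \Big\|\max_{k\le n}a_k^\theta\,x_k\Big\|_{L^q(\nu;E)}\le\big\|K\alpha_n^\theta+\delta\,\one_{Y_0}\big\|_{L^q(\nu)}\le K\,a_n^\theta+\delta\,\nu(Y_0)^{1/q}.
\]
For small $\delta$, these estimates give \eqref{eq:Norming} and \eqref{eq:Majorant}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Let $E_0:=\R$ and $E_i:=L^{p_i}(\mu_i;E_{i-1})=L^{(p_1,\dots,p_i)}$, and put $\theta_i:=p_i'-1=1/(p_i-1)$. All of these spaces are reflexive. Taking $x_k=1$ shows that $\kappa_\theta(\R)\le1$ for every $\theta$. Hence $\kappa_{\theta_1}(E_1)\le1$ by Proposition~\ref{prop:Bochner}.

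For $i\ge1$, the triangle inequality in $L^{(p_1/r_i,\dots,p_i/r_i)}$ shows that $E_i$ is $r_i$-convex with constant one. Propositions~\ref{prop:Bochner} and~\ref{prop:ChangeExponent} therefore give
\[
 \kappa_{\theta_{i+1}}(E_{i+1})\le\kappa_{\theta_{i+1}}(E_i)\le\max\Big\{1,\frac{\theta_i}{\theta_{i+1}}\Big\}^{1/r_i}\kappa_{\theta_i}(E_i).
\]
Since $\theta_i/\theta_{i+1}=(p_{i+1}-1)/(p_i-1)$ and $1+\theta_d=p_d'$, we conclude that $(1+\theta_d)\,\kappa_{\theta_d}(L^{\bp})\le C(\bp)$. Now Theorem~\ref{thm:Criterion} yields both assertions.
\end{proof}

\subsection{Norms given by a submodular functional}\label{sub:Modular}

Recall that $\varphi\in E^*$ is a \emph{subgradient} of $\varrho$ at $y$ if $\varrho(z)\ge\varrho(y)+\la\varphi,z-y\ra$ for all $z\in E$.

\begin{proof}[Proof of Theorem~\ref{thm:Modular}]
Being convex and bounded on bounded sets, $\varrho$ is continuous and weakly lower semicontinuous. Let $L:=\max\{1,\sup_{\|z\|\le2}\varrho(z)\}$. By (a), there is $R>0$ such that $\varrho(u)\le2L\|u\|$ implies $\|u\|\le R$.

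\medskip\noindent
\textbf{Step 1} \emph{(Norming vectors and subgradients):}
Let $g\in E^*_+$ with $\|g\|=1$. We claim that there are $x,y\in E$ and $t\in(0,L]$ such that
\begin{equation}\label{eq:Subgradient}
 0\le x\le y,\qquad\|x\|=\la g,x\ra=1,\qquad tg\text{ is a subgradient of }\varrho\text{ at }y .
\end{equation}

For the Luxemburg norm, the unit ball is $\{\varrho\le1\}$. By reflexivity, $g$ attains its norm at a unit vector $x$, which we may replace by $|x|$. Since $\varrho(0)<1$, the Lagrange multiplier rule for convex problems gives $\lambda\ge0$ with
\[
 \la g,z\ra\le1+\lambda\,(\varrho(z)-1)\qquad\text{for all } z\in E .
\]
The choice $z=2x$ shows that $1\le\lambda L$. Since $\la g,x\ra=1$ and $\varrho(x)\le1$, we also get $\la g,z-x\ra\le\lambda\,(\varrho(z)-\varrho(x))$. Thus \eqref{eq:Subgradient} holds with $y:=x$ and $t:=1/\lambda$.

For the Orlicz norm, let $\varrho^*(\varphi):=\sup_z\big(\la\varphi,z\ra-\varrho(z)\big)$. By (a) and reflexivity, this supremum is finite and attained. The definition of the norm shows that $\|\varphi\|\le1$ if and only if $\la\varphi,z\ra\le1+\varrho(z)$ for all $z$, that is, if and only if $\varrho^*(\varphi)\le1$. The finite convex function $s\mapsto\varrho^*(sg)$ on $\R$ is continuous, and so $\varrho^*(g)=1$. Let $y$ attain this supremum; replacing $y$ by $|y|$, we may assume $y\ge0$. Then $g$ is a subgradient of $\varrho$ at $y$, and
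\[
 \|y\|\ge\la g,y\ra=1+\varrho(y)\ge\|y\| .
\]
Hence $\|y\|=\la g,y\ra\ge1$, and \eqref{eq:Subgradient} holds with $x:=y/\|y\|$ and $t:=1$.

\medskip\noindent
\textbf{Step 2} \emph{(Chains with comparable norms):}
Let $g_1\le\dots\le g_m$ be a chain with $0<\|g_m\|\le2\|g_1\|$. Let $x_k,y_k,t_k$ satisfy \eqref{eq:Subgradient} for $g_k/\|g_k\|$. Then
\[
 \varphi_k:=t_k\,g_k/\|g_k\|\le2L\,g_m/\|g_m\|=:\varphi .
\]
Put $u_0:=0$ and $u_k:=u_{k-1}\vee y_k$, and note that $y_k-y_k\wedge u_{k-1}=u_k-u_{k-1}\ge0$. By (b) and the subgradient inequality at $y_k$,
\[
 \varrho(u_k)-\varrho(u_{k-1})\le\varrho(y_k)-\varrho(y_k\wedge u_{k-1})\le\la\varphi_k,u_k-u_{k-1}\ra\le\la\varphi,u_k-u_{k-1}\ra .
\]
Summation gives $\varrho(u_m)\le\la\varphi,u_m\ra\le2L\|u_m\|$. Therefore $\|\max_kx_k\|\le\|u_m\|\le R$.

\medskip\noindent
\textbf{Step 3} \emph{(General chains):}
Given a chain with $g_1\neq0$, choose $x_k$ for $g_k/\|g_k\|$ as in Step~1. Then \eqref{eq:Norming} holds with $\eps=0$. Fix $n$, and divide the indices $k\le n$ into the groups determined by $2^{-j-1}<\|g_k\|/\|g_n\|\le2^{-j}$, $j\in\N_0$. Step~2 applies to each non-empty group, so that
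\[
 \Big\|\max_{k\le n}\|g_k\|\,x_k\Big\|\le\sum_{j\ge0}2^{-j}\,\|g_n\|\,R=2R\,\|g_n\| .
\]
Thus $\kappa_1(E)\le2R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Examples}]
\textbf{Ad (1):}
Under the stated assumptions, $L^\Phi$ is reflexive and its dual is $L^{\Phi^*}$, up to equivalence of norms; see \cite[Section~2.7]{DHHR}. The functional $\varrho(x):=\int\Phi(\omega,|x(\omega)|)\,d\mu$ satisfies (b) with equality, and (c) holds by definition. Iterating the $\Delta_2$-condition shows that $\varrho$ is bounded on bounded sets. In the same way,
\[
 c_s:=\sup_{\|g\|_{E^*}\le s}\int\Phi^*(\omega,|g(\omega)|)\,d\mu<\infty\qquad\text{for every } s>0 .
\]
Young's inequality gives $\varrho(x)\ge s\|x\|-c_s$ for all $s>0$, which completes the verification of (a).

\medskip\noindent
\textbf{Ad (2):}
This is the special case $\Phi(\omega,t)=t^{p(\omega)}$ of (1).

\medskip\noindent
\textbf{Ad (3):}
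For $1<q\le p<\infty$, the given expression is a norm and the space is reflexive; see \cite[Chapter~4]{BS}. It is the Luxemburg norm of
\[
 \varrho(x):=\|x\|^q=p\int_0^\infty\mu(\{|x|>s\})^{q/p}\,s^{q-1}\,ds ,
\]
which satisfies (a) because $q>1$. The function $t\mapsto t^{q/p}$ is concave. Hence
\[
 \mu(U\cup V)^{q/p}+\mu(U\cap V)^{q/p}\le\mu(U)^{q/p}+\mu(V)^{q/p}
\]
for all sets $U,V$ of finite measure. Applying this to $U=\{x>s\}$ and $V=\{y>s\}$ gives (b).

\medskip\noindent
\textbf{Ad (4):}
This follows from Propositions~\ref{prop:ChangeExponent} and~\ref{prop:Bochner}.

\medskip
The final assertion is Theorem~\ref{thm:Criterion}.
\end{proof}

\section{Sharpness of the ergodic theorem for mixed-norm Lebesgue spaces}\label{sec:Sharpness}

We first note that examples in few variables yield examples in many variables. Let $\bp\in[1,\infty]^d$ and $\emptyset\ne S\subset\{1,\dots,d\}$, and let $\bp_S:=(p_i)_{i\in S}$. Define
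\[
 \iota:L^{\bp_S}\big((0,1)^S\big)\to L^{\bp}(\R^d),\qquad(\iota f)(x):=f\big((x_i)_{i\in S}\big)\,\one_{(0,1)^d}(x).
\]
Let $Q$ be the map in the opposite direction which restricts a function to $(0,1)^d$ and integrates over the variables outside $S$. Then $\iota$ is a positive isometry and $Q\iota=I$. The inequalities of Minkowski and H\"older show that $Q$ is a positive contraction. Thus, every positive contraction $T_0$ on $L^{\bp_S}((0,1)^S)$ gives a positive contraction $\iota T_0Q$ on $L^{\bp}(\R^d)$, and
\begin{equation}\label{eq:Transfer}
 A_n(\iota T_0Q)\,\iota=\iota\,A_n(T_0)\qquad\text{for all } n\in\N .
\end{equation}

\subsection{Optimality of the constant}\label{sub:BestConstant}

We will use the following version of Neveu's approximation, which we prove in Appendix~\ref{sec:Neveu}.

\begin{lemma}\label{lem:Neveu}
Let $E$ be a Banach function space such that $\|M_Tf\|\le C\|f\|$ for all positive contractions $T$ on $E$ and all $f\in E$. Let $(P_i)$ be a family of positive contractions on $E$, indexed by a countable totally ordered set, with $P_iP_j=P_{\min\{i,j\}}$ for all $i,j$. Then $\|\sup_i|P_if|\,\|\le C\|f\|$ for all $f\in E$.
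\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:BestConstant}]
In \eqref{eq:Constant}, the factors with $i<m$ equal $1$. For $i\ge m$ we have $r_i=p_m$, and the product telescopes. This gives the stated formula, and Theorem~\ref{thm:Main} shows that this constant is admissible. By \eqref{eq:Transfer} with $S=\{m,d\}$, it remains to prove the lower bound $p'$ on $L^p(0,1)$ and the lower bound $q'\big(\frac{q-1}{p-1}\big)^{1/p}$ on $L^{(p,q)}((0,1)^2)$.

For $t\in(0,1]$, let $H_t$ be the conditional expectation on $(0,1)$ which replaces a function by its mean on $(0,t)$ and leaves it unchanged on $[t,1)$. Then $H_tH_s=H_{\max\{t,s\}}$. Fix $\tau\in(0,1)$.

\medskip\noindent
\textbf{Step 1} \emph{(One variable):}
This is the classical example for Doob's inequality. Let $0<\gamma<1/p$ and $\phi(s):=s^{-\gamma}$. For $\tau^{\ell+1}\le s<\tau^\ell$, we have $H_{\tau^\ell}\phi(s)=\tau^{-\ell\gamma}/(1-\gamma)$. Hence
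\begin{equation}\label{eq:OneVariable}
 \sup_{\ell\in\N_0}H_{\tau^\ell}\phi\ge\frac{\tau^\gamma}{1-\gamma}\,\phi .
\end{equation}
Applying Lemma~\ref{lem:Neveu}, and letting $\tau\to1$ and $\gamma\to1/p$, gives the lower bound $p'$.

\medskip\noindent
\textbf{Step 2} \emph{(Projections in two variables):}
A weighted change of variables in the inner variable identifies $L^{(p,q)}((0,1)^2)$, isometrically and as a lattice, with
\[
 E:=L^q\big((0,1);L^p(\N_0\times(0,1))\big),
\]
where $\N_0$ carries the counting measure. Let $C$ be an admissible constant for $E$. For $k,\ell\in\N_0$, define $G_{k,\ell}$ on $L^p(\N_0\times(0,1))$ by its action on the copies $\{j\}\times(0,1)$: it is the identity for $j<k$, it is $H_{\tau^\ell}$ for $j=k$, and it is zero for $j>k$. Put
\[
 P_{k,\ell}:=G_{k,\ell}\otimes H_{\tau^k},
\]
where $H_{\tau^k}$ acts on the outer variable. This is a positive contraction on $E$, being the product of a positive contraction applied in each fibre and a conditional expectation on a Bochner space. If $\N_0^2$ is ordered lexicographically, the family $(P_{k,\ell})$ satisfies the hypothesis of Lemma~\ref{lem:Neveu}.

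\medskip\noindent
\textbf{Step 3} \emph{(The test function):}
Let $\beta>0$ and $0<\sigma<1/q$, and put $\alpha:=\sigma-\beta<1$. Define
\[
 f(j,s,y):=\frac{\phi(s)}{\|\phi\|_{L^p}}\,\tau^{-j\beta}\,y^{-\alpha}\,\one_{(0,\tau^j)}(y),\qquad f^\sharp:=\sup_{k,\ell}P_{k,\ell}f .
\]
Taking $k=j$ and using \eqref{eq:OneVariable}, we find
\[
 f^\sharp(j,s,y)\ge\frac{\tau^\gamma}{(1-\gamma)(1-\alpha)}\cdot\frac{\phi(s)}{\|\phi\|_{L^p}}\,\tau^{-j\sigma}\,\one_{(0,\tau^j)}(y).
\]
Let $\tau^{n+1}\le y<\tau^n$. Then $y<\tau^j$ precisely for $j\le n$, and
\[
 \sum_{j=0}^n\tau^{-j\beta p}\le\frac{y^{-\beta p}}{1-\tau^{\beta p}},\qquad
 \sum_{j=0}^n\tau^{-j\sigma p}\ge\frac{y^{-\sigma p}-1}{\tau^{-\sigma p}-1}\ge\frac{(y^{-\sigma}-1)^p}{\tau^{-\sigma p}-1}.
\]
Consequently,
\[
 \|f(\bullet,y)\|_{L^p}\le\frac{y^{-\sigma}}{(1-\tau^{\beta p})^{1/p}},\qquad
 \|f^\sharp(\bullet,y)\|_{L^p}\ge\frac{\tau^\gamma}{(1-\gamma)(1-\alpha)}\cdot\frac{y^{-\sigma}-1}{(\tau^{-\sigma p}-1)^{1/p}} .
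\]
The $L^q(0,1)$-norm of $y^{-\sigma}$ is $(1-\sigma q)^{-1/q}$. Hence $f\in E$, and Lemma~\ref{lem:Neveu} gives
\[
 C\ge\frac{\tau^\gamma}{(1-\gamma)(1-\sigma+\beta)}\,\Big(\frac{1-\tau^{\beta p}}{\tau^{-\sigma p}-1}\Big)^{1/p}\big(1-(1-\sigma q)^{1/q}\big).
\]
We let $\tau\to1$, then $\gamma\to1/p$, and then $\sigma\to1/q$. This yields
\[
 C\ge\frac{p'\,(q\beta)^{1/p}}{1/q'+\beta}.
\]
For $\beta:=\frac{1}{q'(p-1)}$, we have $q\beta=\frac{q-1}{p-1}$ and $1/q'+\beta=p'/q'$, which is the desired bound.
\end{proof}

\subsection{The admissible exponents}\label{sub:Exponents}

\begin{proof}[Proof of Theorem~\ref{thm:Exponents}]
Let $T_jf(x):=f(x+e_j)$ denote translation by the $j$-th unit vector, which is a positive isometry on $E:=L^{\bp}(\R^d)$. Put $I_m:=[m,m+1)$.

\medskip\noindent
\textbf{Ad (1), sufficiency:}
For $k=0$ this is Theorem~\ref{thm:Main}, so let $k\ge1$. Let $E_0\subset E$ consist of the functions that do not depend on $x_1,\dots,x_k$. This sublattice is isometric to $L^{(p_{k+1},\dots,p_d)}$, or to $\R$ if $k=d$, and hence it has the chain property.

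For $f\in E$, the essential supremum $\widetilde f$ of $|f|$ over $x_1,\dots,x_k$ is measurable; see for instance \cite[Appendix~B]{HV}. It belongs to $E_0$, and it satisfies $|f|\le\widetilde f$ and $\|\widetilde f\|=\|f\|$. Therefore, restriction to $E_0$ preserves the norm of every $g\in E_+^*$. Given a chain in $E^*$, the vectors that Definition~\ref{def:Chain} provides for the restricted chain thus also serve for the original one. So $E$ has the chain property, and Theorem~\ref{thm:Criterion} applies.

\medskip\noindent
\textbf{Ad (1), necessity:}
If the condition fails, then either $p_j=1$ for some $j$, or $p_i<\infty=p_j$ for some $i<j$. In both cases we use the standard examples for the Hardy--Littlewood operator.

In the first case, let $f:=\one_{[0,1)^d}$. Then $M_{T_j}f\ge1/(m+1)$ on $[0,1)^d-me_j$ for all $m\in\N_0$, and so $M_{T_j}f\notin E$.

In the second case, let
\[
 f(x):=\sum_{m=0}^\infty\one_{I_m}(x_i)\,\one_{[2^m,2^{m+1})}(x_j)\prod_{\ell\ne i,j}\one_{I_0}(x_\ell).
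\]
As a function of $(x_1,\dots,x_{j-1})$, this is either zero or the indicator function of a unit cube. Hence $\|f\|=1$. If $x_i\in I_m$ and all other coordinates lie in $I_0$, then $A_{2^{m+1}}(T_j)f(x)=1/2$. Since $m$ is arbitrary and $p_i<\infty$, it follows that $M_{T_j}f\notin E$.

\medskip\noindent
\textbf{Ad (2):}
Sufficiency is contained in Theorem~\ref{thm:Main}. If $p_j=\infty$, choose a sequence $(c_m)_{m\ge0}$ in $\{0,1\}$ whose Ces\`aro means diverge. Then $f(x):=\sum_mc_m\one_{I_m}(x_j)\prod_{\ell\ne j}\one_{I_0}(x_\ell)$ belongs to $E$, and $A_n(T_j)f$ diverges on $[0,1)^d$. If $p_j=1$, we use Chacon's example \cite{Chacon64} of a positive contraction on $L^1(0,1)$ and an integrable function whose ergodic averages diverge on a set of positive measure. It transfers to $E$ by \eqref{eq:Transfer} with $S=\{j\}$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:Neveu}}\label{sec:Neveu}

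By the Fatou property, it suffices to consider a finite family $P_1,\dots,P_m$. Put $P_0:=0$ and $P_{m+1}:=I$. The operators $D_j:=P_j-P_{j-1}$, $1\le j\le m+1$, are projections with sum $I$, and $D_iD_j=0$ for $i\ne j$. For an integer $L\ge2$, let $\lambda_j:=1-L^{-2(m+1-j)}$, so that $1>\lambda_1>\dots>\lambda_{m+1}=0$. Then
\[
 T:=\sum_{j=1}^{m+1}\lambda_jD_j=\sum_{j=1}^m(\lambda_j-\lambda_{j+1})\,P_j
\]
is a positive contraction. We have $A_n(T)=\sum_j\psi_n(\lambda_j)D_j$, where $\psi_n(\lambda):=\frac1n\sum_{\ell=0}^{n-1}\lambda^\ell$ satisfies
\[
 1-n(1-\lambda)\le\psi_n(\lambda)\le1\quad\text{and}\quad0\le\psi_n(\lambda)\le\frac1{n(1-\lambda)}\qquad\text{for } 0\le\lambda<1 .
\]
For $1\le i\le m$, put $n_i:=L^{2(m+1-i)-1}$. Then $n_i(1-\lambda_j)=L^{2(j-i)-1}$ is at most $1/L$ for $j\le i$, and at least $L$ for $j>i$. Hence $A_{n_i}(T)\to\sum_{j\le i}D_j=P_i$ in operator norm as $L\to\infty$. Passing to the limit in $\|\max_i|A_{n_i}(T)f|\,\|\le C\|f\|$ proves the lemma.\hfill$\square$

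\section{Dependence of the ergodic theorem on the norm}\label{sec:Renorming}

The following example shows that the hypothesis of Theorem~\ref{thm:Criterion} cannot be replaced by an isomorphic property shared by the reflexive mixed-norm spaces, such as super-reflexivity or the UMD property. It couples two inequivalent sequences at lacunary time scales, as Fackler \cite{Fackler} did for maximal regularity.

\begin{example}\label{exa:Renorming}
Let $p,q\in(1,\infty)$ with $p\ne q$, and let $\delta>0$. We construct a lattice norm $\|\bullet\|_\ast$ on $E:=\ell^q(\ell^p)$ with $\|f\|\le\|f\|_\ast\le(1+2\delta)\|f\|$, and a positive contraction $T$ on $(E,\|\bullet\|_\ast)$ for which $M_T$ is unbounded.

Put $r:=\max\{p,q\}$ and $s:=\min\{p,q\}$. Take the unit vectors of one row and of one column, and omit the vector they share. This gives disjoint sequences $(e_k)_{k\ge1}$ and $(e_k')_{k\ge1}$ that span $\ell^r$ and $\ell^s$, respectively. With $\lambda_k:=1-2^{-k}$, define
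\[
 Te_k:=\lambda_ke_k+\delta\,2^{-k}e_k',\qquad Te_k':=\lambda_ke_k',
\]
and let $T$ vanish on the other unit vectors. Then $T^ne_k=\lambda_k^ne_k+\delta\,n\,2^{-k}\lambda_k^{n-1}e_k'$. Since $\lambda_{k+1}-\lambda_k=2^{-k-1}$, we get for $n\ge1$ that
\[
 \|T^n\|\le1+\delta\sum_{k\ge1}n\,2^{-k}\lambda_k^{n-1}\le1+2\delta\int_0^1n\,t^{n-1}\,dt=1+2\delta .
\]
Thus $\|f\|_\ast:=\sup_{n\ge0}\|T^n|f|\,\|$ is a lattice norm with the stated bounds, and $T$ is a contraction for it. On the other hand, $\lambda_k^{2^k}\ge1/4$, and so
\[
 A_{2^k}e_k\ge\frac{\delta}{4}\,2^{-2k}\sum_{n<2^k}n\,e_k'\ge\frac\delta{16}\,e_k' .
\]
For $f_m:=e_1+\dots+e_m$, this gives $\|M_Tf_m\|\ge\frac{\delta}{16}\,m^{1/s}$, whereas $\|f_m\|=m^{1/r}$. Since $s<r$, the operator $M_T$ is unbounded.
\end{example}

\begin{rem*}
Take $F:=(E,\|\bullet\|_\ast)$ and a one-point measure space in Theorem~\ref{thm:Main}. The example then shows that, for a general reflexive lattice $F$, the supremum in the maximal inequality cannot be moved inside the norm of $F$. The vector-valued and mixed-norm versions are therefore different statements.
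\end{rem*}

\end{document}
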